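\documentclass{amsart}
\usepackage{amssymb, amsfonts}
\usepackage[all]{xy}
\usepackage[margin=1in]{geometry}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defn}[lem]{Definition}
\newtheorem*{thm*}{Theorem}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\DB}{{\mathcal D\mathcal B}}
\newcommand{\Fil}{{\mathrm{Fil}}}
\newcommand{\Griff}{{\mathrm{Griff}}}
\newcommand{\Hom}{{\mathrm{Hom}}}
\newcommand{\End}{{\mathrm{End}}}
\newcommand{\Aut}{{\mathrm{Aut}}}
\newcommand{\colim}{{\mathrm{colim}}}

\title{Hodge-Tate bounds for torsion cycles and Abel-Jacobi images}
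\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lichtenbaum cohomology reaches every torsion point of the intermediate Jacobians of a smooth projective complex variety $X.$ We bound the part that algebraic cycles reach, at every prime $p$ and with no hypothesis on the reduction of $X.$ The Abel-Jacobi image of the $p$-primary torsion cycles of codimension $r$ has corank at most $2h^{r,r-1},$ and the unramified cohomology $H^i_{nr}(X,\Z/a)$ contains $(\Z/a)^{2h^{i,0}}$ for all $a,i\geq1.$ Modulo a subrepresentation defined by Hodge-Tate weights, the $\Z_p$-span of the $p$-adic Abel-Jacobi image of all cycles is the direct sum of a finite group and a free module. Under an integral form of the Tate conjecture for endomorphisms of $H^3$ and the generalized Hodge conjecture for $H^3,$ the Griffiths group of codimension two cycles has finite torsion.
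\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective complex variety. The Abel-Jacobi map to the Griffiths intermediate Jacobian $J^r(X)$ factors through the homological part of Lichtenbaum cohomology (\cite{RS, Kohrita}):
\begin{equation}\label{triangle}
\xymatrix{CH^r_{hom}(X)\ar[rr]\ar[dr]_-{AJ} && H^{2r}_{L,hom}(X,\Z(r))\ar[dl]^-{AJ_L}\\ & J^r(X).}
\end{equation}
The horizontal arrow is an isomorphism after tensoring with $\Q.$ The group on the right is divisible, and $AJ_L$ is bijective on torsion. For these facts, and for their extension to arbitrary varieties, see \cite[Proposition 5.1]{RS} and \cite[Section 6]{Kohrita}.

This article is about the integral structure of the left side of (\ref{triangle}). Algebraically trivial cycles form a divisible group, which maps onto an abelian subvariety $J^r_{alg}(X)\subset J^r(X).$ The question is how much torsion and divisibility the remaining cycles contribute, that is, the classes in $\Griff^r(X)=CH^r_{hom}(X)/CH^r_{alg}(X).$ For instance, it is not known whether $\Griff^2(X)$ has finite torsion. Finiteness fails in codimension three (\cite{Schreieder}), and it fails in codimension two over the algebraic closure of a finite field (\cite{Schoen finite}).

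Write $h^{j,u}=\dim H^u(X,\Omega^j_X),$ and let $A\{p\}$ be the $p$-primary torsion of an abelian group $A.$ Our first result contains analogues of the inequality $\rho\leq h^{1,1}$ for the Picard number.

\begin{thm*}[{Corollaries~\ref{cor: corank} and~\ref{cor: unramified}; cf. \cite{BE, FKW}}]
For every smooth projective complex variety $X$ and every prime $p,$
\begin{enumerate}
\item The subgroup $AJ(CH^r_{hom}(X)\{p\})$ of $J^r(X)$ has corank at most $2h^{r,r-1}.$
\item The group $\Griff^2(X)\{p\}$ has corank at most $2(h^{2,1}-\dim J^2_{alg}(X)).$
\item For all $a,i\geq 1,$ the group $H^i_{nr}(X,\Z/a)$ contains $(\Z/a)^{2h^{i,0}}.$
\end{enumerate}
\end{thm*}

In particular, a nonzero holomorphic form of positive degree forces nonzero unramified cohomology modulo every prime. Behind these bounds is a subspace $S^c\subset H^i(X,\Q_p),$ the largest Galois subrepresentation with Hodge-Tate weights at most $i-c$ at all places above $p$ (Definition~\ref{defn: S}). We show that its image contains the coniveau filtration $N^cH^i(X,\Q_p/\Z_p)$ up to a finite group (Theorem~\ref{thm: coniveau}).

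The same subspace controls cycles of infinite order. Let $T'$ be the image of $H^{2r-1}(X,\Z_p(r))$ in the quotient of $H^{2r-1}(X,\Q_p(r))$ by $S^{r-1}(r).$

\begin{thm*}[{Theorem~\ref{thm: lattice}}]
For every smooth projective complex variety $X,$ every $r$ and every prime $p,$ the image of the $p$-adic Abel-Jacobi map
$$\Griff^r(X)\otimes\Z_p\longrightarrow \colim_{k'}H^1(k',T')$$
is the direct sum of a finite group and a free $\Z_p$-module. Here $k'$ runs over the finitely generated subfields of $\C$ containing a fixed field of definition of $X.$
\end{thm*}

The target is divisible, and no bound is placed on the fields of definition of the cycles. The theorem therefore says that algebraic cycles span a lattice, possibly of infinite rank, in a group where Lichtenbaum classes are infinitely divisible. It can be read as a substitute for the theorem of the base in higher codimension.

To return to (\ref{triangle}), let $J^r_h(X)\subset J^r(X)$ be the abelian variety attached to the largest sub-Hodge structure of $H^{2r-1}(X,\Q)$ of type $\{(r,r-1),(r-1,r)\}.$ The generalized Hodge conjecture predicts $J^r_{alg}(X)=J^r_h(X).$ Condition (T) below (Definition~\ref{defn: T}) asks that a cohomology group satisfy the analogue of Faltings's theorem on Tate modules.

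\begin{thm*}[{Corollary~\ref{cor: finite} and Proposition~\ref{prop: abelian}}]
Suppose that $H^{2r-1}(X)$ satisfies {\rm (T)}, as it does when $X$ is an abelian variety satisfying the Mumford-Tate conjecture. Then the whole torsion subgroup of $\Griff^r(X)$ has finite image in $J^r(X)/J^r_h(X).$ If moreover $r=2$ and $J^2_{alg}(X)=J^2_h(X),$ then $\Griff^2(X)_{tor}$ is finite.
\end{thm*}

The first two theorems are unconditional, but they fall short of a full answer in two respects. We do not prove the finiteness of $\Griff^2(X)_{tor}$ for all $X,$ and our freeness theorem concerns the $p$-adic Abel-Jacobi map rather than that of Griffiths.

The idea of restricting coniveau modulo $p$ by $p$-adic Hodge theory, and of deducing non-divisibility of cycles from the Galois action, is due to Bloch and Esnault \cite{BE}, who assume good ordinary reduction. Schoen \cite{Schoen mod n} and Totaro \cite{Totaro} used it to find varieties with infinite Chow groups modulo $p.$ Farb, Kisin and Wolfson \cite{FKW} removed ordinarity by means of prismatic cohomology. They showed that the image of $H^i(X,\F_p)$ at the generic point has dimension at least $h^{i,0}$ for large $p,$ and Scavia \cite{Scavia} applied this to Chow groups. Colliot-Th\'el\`ene and Schreieder \cite{CTS} prove divisibility results in the opposite direction. Our argument needs no integral model. It works with the Poincar\'e dual group, and uses the cohomological dimension of an adic space to produce one lattice in the Hodge-Tate filtration that restricts to zero on all subvarieties of small dimension at once.

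The paper is organized as follows. Section~\ref{section: prelim} defines the subspaces $S^c$ and estimates their dimensions. Section~\ref{section: vanishing} constructs the lattice just mentioned. We apply it to torsion classes in Section~\ref{section: torsion} and to arbitrary cycles in Section~\ref{section: AJ}. Section~\ref{section: Griffiths} compares $S^c$ with Hodge theory and treats all primes together.

\vspace{12pt}
\emph{Convention.}
The variety $X$ is smooth, projective and connected of dimension $d$ over $\C.$ We fix a model $X_k$ over a finitely generated subfield $k\subset\C.$ Its algebraic closure in $\C$ is $\bar k,$ and $G_k=\mathrm{Gal}(\bar k/k).$ Betti and \'etale cohomology are identified, and $V^i:=H^i(X,\Q_p).$ The Poincar\'e pairing and its scalar extensions are written $\langle\ ,\ \rangle.$ Tate twists are omitted where the Galois action plays no role. A class lies in $N^c$ if it vanishes outside a closed subset of codimension at least $c.$ The ring of integers of $\C_p$ is $\cO,$ with maximal ideal $\m.$ A group isomorphic to the sum of $(\Q_p/\Z_p)^n$ and a finite group has corank $n.$

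\section{Preliminaries: Hodge-Tate weights}\label{section: prelim}

By a \emph{place} we mean a field embedding $v:\bar k\longrightarrow\bar\Q_p.$ The field $K=\Q_p\cdot v(k)$ is finite over $\Q_p,$ and $v$ induces a homomorphism $G_K\longrightarrow G_k.$ Comparing transcendence degrees shows that $v$ extends to an isomorphism $\C\cong\C_p,$ and also to an embedding $\bar k'\longrightarrow\bar\Q_p$ for any finitely generated $k'\supset k.$ The resulting identification of the \'etale cohomology of $X$ with that of $X_{\C_p}:=X_k\otimes_v\C_p$ depends only on $v.$

We say that $\C_p(-j)$ has \emph{weight} $j.$ By \cite{Tate}, there is no nonzero equivariant $\C_p$-linear map between twists of different weights. By \cite{Faltings}, there is a $G_K$-equivariant decomposition
\begin{equation}\label{HT}
V^i\otimes\C_p\cong\bigoplus_j H^{i-j}(X_K,\Omega^j)\otimes_K\C_p(-j).
\end{equation}
Let $\Fil^v_nV^i\subset V^i\otimes\C_p$ be the sum of the terms with $j\leq n.$ Since the Poincar\'e pairing takes values in $\C_p(-d),$
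\begin{equation}\label{orthogonal}
\Fil^v_nV^i=(\Fil^v_{d-n-1}V^{2d-i})^\perp.
\end{equation}

\begin{defn}\label{defn: S}
The {\bf Hodge-Tate coniveau filtration} is given by
$$S^cV^i:=\{x\in V^i\mid x\otimes1\in\Fil^v_{i-c}V^i\text{ for every place }v\}.$$
\end{defn}

We have $\Fil_n^{v\circ g}=g^{-1}\Fil_n^v$ for $g\in G_k.$ Hence $S^cV^i$ is stable under $G_k,$ and it is the largest subrepresentation whose weights are at most $i-c$ at all places.

\begin{lem}\label{lem: average}
Let $Q$ be a $G_k$-subquotient of $V^i,$ and let $t_v(Q)$ be the sum of its weights at $v.$ There are places $v$ and $v'$ with
$$t_v(Q)\leq \tfrac i2\dim Q\leq t_{v'}(Q).$$
\end{lem}

\begin{proof}
Let $k_0$ be the algebraic closure of $\Q$ in $k.$ Extend $X_k$ to a smooth projective family over a smooth geometrically connected $k_0$-variety $B$ with function field $k.$ Then $G_k$ acts on $Q$ through $\pi_1(B).$ The kernel of $\pi_1(B)^{ab}\longrightarrow G_{k_0}^{ab}$ is finite (\cite[Theorem 1]{Katz-Lang}), so some positive power $\chi=(\det Q)^{\otimes N}$ is a character of $G_{k_0}.$

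Every embedding $\tau:k_0\longrightarrow\bar\Q_p$ is the restriction of a place $v,$ and $\chi$ is Hodge-Tate of weight $Nt_v(Q)$ at $\tau.$ Thus $\chi$ comes from an algebraic Hecke character (\cite[Chapters II and III]{Serre}). The Weil conjectures for the fiber over a closed point of $B$ show that $\chi$ is pure of Frobenius weight $Ni\dim Q.$ The average of the infinity type of an algebraic Hecke character is half of its Frobenius weight. So the average of $t_v(Q)$ over the embeddings $\tau$ is $\frac i2\dim Q.$
\end{proof}

\begin{prop}\label{prop: dimension}
For $i,r\geq1,$ we have $\dim V^i/S^1V^i\geq 2h^{i,0}$ and $\dim S^{r-1}V^{2r-1}\leq 2h^{r,r-1}.$
\end{prop}

\begin{proof}
At every place, the weights of $Q=V^i/S^1V^i$ are non-negative, and $i$ occurs $h^{i,0}$ times. Hence $t_v(Q)\geq ih^{i,0},$ and Lemma~\ref{lem: average} gives the first inequality.

Now let $Q=S^{r-1}V^{2r-1}.$ Its weights are at most $r,$ and $r$ occurs at most $h^{r,r-1}$ times. For a suitable place $v',$
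$$(r-\tfrac12)\dim Q\leq t_{v'}(Q)\leq (r-1)\dim Q+h^{r,r-1},$$
which is the second inequality.
\end{proof}

\section{Integral vanishing on subvarieties}\label{section: vanishing}

Fix a place $v.$ Let $\cX$ be the adic space of $X_{\C_p},$ let $|\cX|$ be its topological space, and let $\nu$ be the projection from its pro-\'etale site to $|\cX|.$ Put
$$M:=R\nu_*\widehat\cO^+_\cX.$$
\'Etale cohomology with finite coefficients is unchanged by passing from a proper $\C_p$-scheme to its adic space (\cite{Huber}). We use three further results.

\begin{itemize}
\item[(a)] For a proper, possibly singular, rigid space $\cZ$ over $\C_p,$ the kernel and the cokernel of
$$H^b(\cZ_{\acute et},\Z/p^s)\otimes_{\Z_p}\cO\longrightarrow H^b(\cZ_{\acute et},\cO_\cZ^+/p^s)$$
are killed by $\m.$ This is the primitive comparison theorem \cite[Theorem 3.17]{Scholze survey} for $s=1,$ and it follows for all $s$ by induction.
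\item[(b)] The map $H^b(X,\Z_p)\otimes\cO\longrightarrow H^b(|\cX|,M)$ is an isomorphism after inverting $p,$ and canonically $\mathcal H^j(M[1/p])\cong\Omega^j_\cX(-j)$ (\cite{Scholze rigid} and \cite[Theorem 3.20 and Proposition 3.23]{Scholze survey}). The references use the \'etale site in place of $|\cX|.$ This makes no difference, since coherent sheaves have no higher \'etale cohomology on affinoids.
\item[(c)] For $\cZ$ as in (a), every abelian sheaf on $|\cZ|$ has vanishing cohomology in degrees greater than $\dim\cZ$ (\cite[Proposition 2.5.8]{dJvdP}).
\end{itemize}

A finite direct sum of modules $\cO/p^t$ has no nonzero element killed by $\m.$ The map in (a) is therefore injective. Also, cohomology on $|\cX|$ commutes with inverting $p,$ because this space is spectral.

The spectral sequence of the truncation filtration of $M[1/p]$ degenerates for dimension reasons. So $H^b(|\cX|,\tau_{\leq a}M)[1/p]$ is a $G_K$-stable subspace of $V^b\otimes\C_p$ with weights at most $a,$ and the quotient has weights greater than $a.$ In other words,
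\begin{equation}\label{truncation}
H^b(|\cX|,\tau_{\leq a}M)[1/p]=\Fil^v_aV^b.
\end{equation}

\begin{defn}
Let $\Lambda^b_{a,v}\subset H^b(X,\Z_p)\otimes\cO$ be the submodule of elements whose image in $H^b(|\cX|,M)$ lifts to $H^b(|\cX|,\tau_{\leq a}M).$
\end{defn}

By (b) and (\ref{truncation}), we have $\Lambda^b_{a,v}[1/p]=\Fil^v_aV^b.$ The cohomology of subvarieties can have torsion of unbounded order, and the point of the next proposition is that $\Lambda^b_{a,v}$ does not depend on $Z.$

\begin{prop}\label{prop: vanishing}
Let $Z\subset X_{\C_p}$ be a closed subset with $\dim Z<b-a.$ Then $\Lambda^b_{a,v}$ maps to zero in $H^b(Z,\Z_p)\otimes\cO.$
\end{prop}

\begin{proof}
Let $\iota:\cZ\hookrightarrow\cX$ be the adic space of $Z,$ and let $\lambda$ denote the projection from an \'etale site to the underlying topological space. Reduction modulo $p^s$ and restriction give maps
$$M\longrightarrow R\lambda_*(\cO^+_\cX/p^s)\longrightarrow\iota_*R\lambda_*(\cO^+_\cZ/p^s).$$
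By adjunction, the induced map on the cohomology of $\tau_{\leq a}M$ factors as
$$H^b(|\cX|,\tau_{\leq a}M)\longrightarrow H^b(|\cZ|,\iota^{-1}\tau_{\leq a}M)\longrightarrow H^b(\cZ_{\acute et},\cO^+_\cZ/p^s).$$
The middle group vanishes by (c), since $b>a+\dim Z.$

Let $y\in\Lambda^b_{a,v}.$ By the injectivity of the map in (a), the image of $y$ in $H^b(Z,\Z/p^s)\otimes\cO$ is zero. Now $H^b(Z,\Z_p)/p^s$ injects into $H^b(Z,\Z/p^s),$ and $\cO$ is flat over $\Z_p.$ Hence $y|_Z$ is divisible by $p^s$ in $H^b(Z,\Z_p)\otimes\cO$ for every $s.$ This module is $p$-adically separated, so $y|_Z=0.$
\end{proof}

If the dimension of $Z$ is smaller by one, the vanishing has a canonical reason, and we get a lift to relative cohomology.

\begin{prop}\label{prop: lifting}
Let $K'/K$ be a finite extension, and let $Z\subset X_{\C_p}$ be a closed subset defined over $K'$ with $\dim Z<b-a-1.$ There is a $G_{K'}$-equivariant $\C_p$-linear map
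$$\theta:\Fil^v_aV^b\longrightarrow H^b(X_{\C_p},Z;\Q_p)\otimes\C_p$$
which lifts the inclusion into $V^b\otimes\C_p$ and sends $p\Lambda^b_{a,v}$ into the image of $H^b(X_{\C_p},Z;\Z_p)\otimes\cO.$
\end{prop}

\begin{proof}
Keep the previous notation, let $j$ be the inclusion of the complement of $|\cZ|,$ and put $L=H^b(|\cX|,\tau_{\leq a}M).$ By (c), the complex $\iota^{-1}\tau_{\leq a}M$ has no hypercohomology in degrees $b-1$ and $b.$ Therefore
$$H^b(|\cX|,j_!j^{-1}\tau_{\leq a}M)\buildrel\cong\over\longrightarrow L.$$

Let $\mathcal I_s$ be the complex of \'etale sheaves $[\cO^+_\cX/p^s\longrightarrow\iota_*\cO^+_\cZ/p^s]$ in degrees $0$ and $1.$ In the derived category of $|\cX|,$ there are no nonzero maps from an object $j_!A$ to an object $\iota_*B.$ So the map $j_!j^{-1}\tau_{\leq a}M\longrightarrow R\lambda_*(\cO^+_\cX/p^s)$ lifts uniquely to $R\lambda_*\mathcal I_s.$ We obtain $\cO$-linear maps
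$$\theta_s:L\longrightarrow H^b(\cX_{\acute et},\mathcal I_s).$$
By uniqueness, they are $G_{K'}$-equivariant and compatible as $s$ varies.

By (a), the five lemma and the equality $\m^2=\m,$ the kernel and the cokernel of
$$P_s:=H^b(X_{\C_p},Z;\Z/p^s)\otimes\cO\longrightarrow H^b(\cX_{\acute et},\mathcal I_s)$$
are killed by $\m.$ As before, the kernel is then zero. Thus $p\theta_s$ factors uniquely through $P_s.$ The groups $H^*(X_{\C_p},Z;\Z_p)$ are finitely generated, so passing to the limit gives an equivariant map
$$\theta':L\longrightarrow{\lim}_s P_s=H^b(X_{\C_p},Z;\Z_p)\otimes\cO.$$
If $\eta\in L$ lifts the image of $y\in\Lambda^b_{a,v},$ then $\theta'(\eta)$ maps to $py$ in $H^b(X,\Z_p)\otimes\cO.$ Indeed, this can be checked modulo $p^s,$ where it follows from the injectivity of (a) for $\cX.$ In view of (\ref{truncation}), the map $\theta=p^{-1}\theta'[1/p]$ has the required properties.
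\end{proof}

The last result of this section is needed only in Section~\ref{section: Griffiths}. It is close in spirit to \cite{FKW}. Let $\varpi=\zeta_p-1\in\cO,$ where $\zeta_p$ is a primitive $p$-th root of unity.

\begin{prop}\label{prop: good}
Suppose that $X_K$ has a smooth proper model over $\cO_K$ with torsion-free Hodge cohomology. If $y\in H^b(X,\Z_p)\otimes\cO$ maps into $\Fil^v_aV^b,$ then $\varpi^by\in\Lambda^b_{a,v}.$
\end{prop}

\begin{proof}
Let $\mathfrak X$ be the $p$-adic completion of the model over $\cO,$ with specialization map $sp:|\cX|\longrightarrow\mathfrak X.$ Put $M_0=Rsp_*M$ and $\widetilde\Omega=L\eta_\varpi M_0.$ By \cite[Theorem 8.3]{BMS}, we have $\mathcal H^j(\widetilde\Omega)\cong\Omega^j_{\mathfrak X}.$ By \cite[Lemmas 6.9 and 6.10]{BMS}, there are maps
$$\tau_{\leq b}M_0\longrightarrow\widetilde\Omega\longrightarrow M_0$$
whose composition is $\varpi^b$ times the canonical map, and the second one is an isomorphism after inverting $p.$ Hence the image of $\varpi^by$ in $H^b(\mathfrak X,M_0)$ lifts to some $\tilde y\in H^b(\mathfrak X,\widetilde\Omega).$

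The spectral sequence $H^u(\mathfrak X,\Omega^j_{\mathfrak X})\Longrightarrow H^{u+j}(\mathfrak X,\widetilde\Omega)$ has torsion-free terms and degenerates after inverting $p.$ So it degenerates. Consequently the image $F$ of $H^b(\mathfrak X,\tau_{\leq a}\widetilde\Omega)$ in $H^b(\mathfrak X,\widetilde\Omega)$ has torsion-free quotient.

The map $\tau_{\leq a}\widetilde\Omega\longrightarrow M_0$ factors through $Rsp_*\tau_{\leq a}M,$ since $Rsp_*\tau_{>a}M$ lies in degrees greater than $a.$ Thus $F[1/p]\subset\Fil^v_aV^b,$ with equality by a count of dimensions. It follows that $\tilde y\in F,$ and the same factorization shows that $\varpi^by\in\Lambda^b_{a,v}.$
\end{proof}

\section{Torsion classes of given coniveau}\label{section: torsion}

\begin{lem}\label{lem: pairing}
Suppose that the image $\bar x\in H^i(X,\Q_p/\Z_p)$ of $x\in V^i$ lies in $N^c.$ Then $\langle x,y\rangle\in\cO$ for every place $v$ and every $y\in\Lambda^{2d-i}_{d-i+c-1,v}.$
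\end{lem}

\begin{proof}
Put $b=2d-i$ and $a=d-i+c-1.$ There is a closed subset $Z\subset X$ with $\dim Z\leq d-c<b-a$ such that $\bar x$ comes from
$$H^i_Z(X,\Q_p/\Z_p)\cong H_b(Z,\Q_p/\Z_p)\cong\Hom_{\Z_p}(H^b(Z,\Z_p),\Q_p/\Z_p).$$
So the map $\langle\bar x,-\rangle:H^b(X,\Z_p)\otimes\cO\longrightarrow\C_p/\cO$ factors through $H^b(Z,\Z_p)\otimes\cO.$ Extend $v$ to an isomorphism $\C\cong\C_p$ and apply Proposition~\ref{prop: vanishing}.
\end{proof}

\begin{thm}\label{thm: coniveau}
The maximal divisible subgroup of $N^cH^i(X,\Q_p/\Z_p),$ which has finite index, is contained in the image of $S^cV^i.$ Moreover, $N^cV^i\subset S^cV^i.$
\end{thm}

\begin{proof}
The group $H^i(X,\Q_p/\Z_p)$ has finite corank, and its maximal divisible subgroup is the image of $V^i.$ So the maximal divisible subgroup of $N^c$ has finite index, and it is the image of the largest subspace $U\subset V^i$ that maps into $N^c.$ Clearly $N^cV^i\subset U.$

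Let $x\in U.$ Applying Lemma~\ref{lem: pairing} to $p^{-s}x$ for all $s$ shows that $x$ is orthogonal to $\Fil^v_{d-i+c-1}V^{2d-i}$ for every $v.$ By (\ref{orthogonal}), $x\in S^cV^i.$
\end{proof}

We recall how torsion cycles enter. Since $CH^r_{alg}(X)$ is divisible, there is an exact sequence
\begin{equation}\label{torsion sequence}
0\longrightarrow CH^r_{alg}(X)_{tor}\longrightarrow CH^r_{hom}(X)_{tor}\longrightarrow\Griff^r(X)_{tor}\longrightarrow0.
\end{equation}
The first group maps onto $J^r_{alg}(X)_{tor}.$ On the second, $AJ$ agrees up to sign with Bloch's map to $H^{2r-1}(X,\Q/\Z),$ whose image lies in $N^{r-1}$ by construction (\cite{Bloch}). Bloch's map is injective for $r=2$ (\cite[Section 18]{MS}). Hence
\begin{equation}\label{injection}
\Griff^2(X)_{tor}\hookrightarrow J^2(X)/J^2_{alg}(X).
\end{equation}

\begin{cor}\label{cor: corank}
The group $AJ(CH^r_{hom}(X)\{p\})$ has corank at most $2h^{r,r-1},$ and $\Griff^2(X)\{p\}$ has corank at most $2(h^{2,1}-\dim J^2_{alg}(X)).$
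\end{cor}

\begin{proof}
The first bound follows from Theorem~\ref{thm: coniveau} and Proposition~\ref{prop: dimension}. By (\ref{torsion sequence}) and (\ref{injection}), $\Griff^2(X)\{p\}$ is the quotient of $AJ(CH^2_{hom}(X)\{p\})$ by $J^2_{alg}(X)\{p\},$ and the latter has corank $2\dim J^2_{alg}(X).$
\end{proof}

For example, $CH^2(X)\{p\}$ is finite for every $p$ if $X$ is a rigid Calabi-Yau threefold.

\begin{cor}\label{cor: unramified}
For $a,i\geq1,$ the group $H^i_{nr}(X,\Z/a)$ contains $(\Z/a)^{2h^{i,0}}.$
\end{cor}

\begin{proof}
We may assume $a=p^s.$ The quotient $H^i(X,\Q_p/\Z_p)/N^1$ is a subgroup of $H^i_{nr}(X,\Q_p/\Z_p).$ It has corank at least $2h^{i,0}$ by Theorem~\ref{thm: coniveau} and Proposition~\ref{prop: dimension}. The norm residue theorem \cite{Voevodsky}, applied to $\C(X)$ and to the function fields of its divisors, identifies $H^i_{nr}(X,\Z/p^s)$ with the $p^s$-torsion of $H^i_{nr}(X,\Q_p/\Z_p).$
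\end{proof}

The exponent is attained by curves for $i=1$ and by K3 surfaces of Picard number $20$ for $i=2.$

We can also say when the theorem of \cite{RS, Kohrita} has a chance to hold for motivic cohomology $H^m_M(X,\Z(n))=CH^n(X,2n-m).$

\begin{cor}
Let $m\leq 2n.$ If the cycle map $H^m_M(X,\Z(n))\{p\}\longrightarrow H^m_\DB(X,\Z(n))\{p\}$ has finite cokernel for one prime $p,$ then $h^{j,m-1-j}=0$ for all $j>n.$
\end{cor}

\begin{proof}
Put $i=m-1.$ By \cite[Proposition 6.3 and Remark 6.6]{Kohrita}, the target is $H^i(X,\Q_p/\Z_p),$ and the image is that of $H^i_M(X,\Q_p/\Z_p(n)).$ A class in the last group is represented by a cycle of dimension $d+n-i$ on $X\times\Delta^{2n-i}.$ So the image lies in $N^{i-n}.$ Theorem~\ref{thm: coniveau} gives $S^{i-n}V^i=V^i,$ and we conclude by (\ref{HT}).
\end{proof}

\section{The image of the $p$-adic Abel-Jacobi map}\label{section: AJ}

Fix $r$ and put $e=d-r.$ Let $T$ be $H^{2r-1}(X,\Z_p(r))$ modulo torsion, and set
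$$V=T[1/p],\qquad S=(S^{r-1}V^{2r-1})(r),\qquad T'=T/(T\cap S).$$
For a closed subset $Z\subset X$ of dimension at most $e,$ let
$$E_Z:=\Hom_{\Z_p}(H^{2e+1}(X,Z;\Z_p(e)),\Z_p).$$
This is the relative homology $H_{2e+1}(X,Z)$ modulo torsion. Put $\cE=\colim_ZE_Z.$ The homology sequences of the pairs $(X,Z)$ give an exact sequence of $\Aut(\C/k)$-modules
\begin{equation}\label{extension}
0\longrightarrow T\longrightarrow\cE\buildrel\partial\over\longrightarrow Z^r_{hom}(X)\otimes\Z_p\longrightarrow0,
\end{equation}
where $Z^r_{hom}(X)$ is the group of homologically trivial cycles.

In what follows, $k'$ denotes a finitely generated extension of $k$ in $\C.$ If the components of $Z$ are defined over $k',$ then $\Aut(\C/k')$ acts on $E_Z$ through its quotient $G_{k'}.$ For $\epsilon\in E_Z,$ the cocycle $g\mapsto g\epsilon-\epsilon$ represents, up to sign, the $p$-adic Abel-Jacobi invariant of $\partial\epsilon$ in the continuous cohomology group $H^1(k',T)$ (\cite[Section 9]{Jannsen}). Projecting to $T'$ gives
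$$AJ'_p:CH^r_{hom}(X)\otimes\Z_p\longrightarrow\colim_{k'}H^1(k',T').$$

\begin{thm}\label{thm: lattice}
The map $AJ'_p$ factors through $\Griff^r(X)\otimes\Z_p.$ Its image is the direct sum of a finite group and a free $\Z_p$-module of at most countable rank.
\end{thm}

\begin{proof}
Let $\cE_0\subset\cE[1/p]$ consist of the elements $\phi$ such that, for some $k',$ we have $g\phi-\phi\in S$ for all $g\in\Aut(\C/k').$ It is a $\Q_p$-subspace which contains $S$ and is stable under $\Aut(\C/k).$ A cycle is killed by $AJ'_p$ exactly when it has a lift in $\cE\cap\cE_0.$ So the image of $AJ'_p$ is
\begin{equation}\label{image}
\Gamma=\cE/(T+\cE\cap\cE_0).
\end{equation}

\emph{Step 1: the $\Z_p$-module $(V\cap(\cE+\cE_0))/S$ is finitely generated.}
Let $x=\epsilon+\phi\in V,$ with $\epsilon\in\cE$ and $\phi\in\cE_0.$ Choose $Z$ with $\epsilon\in E_Z.$ Choose $k'$ such that $Z$ is defined over $k'$ and $G_{k'}$ fixes $\phi$ modulo $S.$ Then $W=S+\Q_p\phi$ is a subrepresentation of $E_Z[1/p],$ and the action on $W/S$ is trivial.

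Let $v$ be any place. Extend it to $\bar k'\longrightarrow\bar\Q_p,$ and let $K'$ be the field generated over $\Q_p$ by the image of $k'.$ Proposition~\ref{prop: lifting} applies to $Z$ with $b=2e+1$ and $a=e-1.$ Twisting $\theta$ by $\Z_p(e)$ and evaluating on $W$ gives a $G_{K'}$-equivariant map
$$(\Fil^v_{e-1}V^{2e+1})(e)\longrightarrow\Hom_{\Q_p}(W,\C_p).$$
By (\ref{orthogonal}) and the definition of $S,$ it takes values in $\Hom_{\Q_p}(W/S,\C_p),$ which has weight zero. The source has negative weights, so the map vanishes. Consequently
\begin{equation}\label{bound}
\langle x,y\rangle=\langle\epsilon,\theta(y)\rangle\in p^{-1}\cO\qquad\text{for all }y\in\Lambda^{2e+1}_{e-1,v}.
\end{equation}
The modules $\Lambda^{2e+1}_{e-1,v}$ depend on neither $Z$ nor $k'.$

As $v$ and $y$ vary, the maps $\langle-,y\rangle:V\longrightarrow\C_p$ have common kernel $S.$ Finitely many of them therefore embed $V/S$ into some $\C_p^N.$ By (\ref{bound}), the module in question is bounded for the induced norm on $V/S.$ This proves the claim.

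In particular, $V\cap\cE_0=S.$ Let $\cL$ be the image of $\cE$ in $\cE[1/p]/\cE_0.$ Then $T'\subset\cL,$ and $\Gamma=\cL/T'$ by (\ref{image}).

\emph{Step 2: $\cL$ contains no $\Q_p$-line.}
Suppose that $\Q_p\epsilon\subset\cE+\cE_0.$ Choose $k'$ over which the components of $\partial\epsilon$ are defined, and let $g\in\Aut(\C/k').$ Then $x=g\epsilon-\epsilon$ lies in $V.$ Since $\cE+\cE_0$ is stable under $g,$ it contains $\Q_px.$ Step 1 now forces $x\in S.$ Thus $\epsilon\in\cE_0.$

\emph{Step 3: algebraically trivial cycles are killed.}
Such a cycle $z,$ with support $Z,$ is homologous to zero on a closed subset $Y\supset Z$ of dimension at most $e+1.$ So it has a lift $\epsilon\in\cE$ coming from $H_{2e+1}(Y,Z).$ If $Y$ and the components of $Z$ are defined over $k',$ and $g\in\Aut(\C/k'),$ then $g\epsilon-\epsilon$ comes from $H_{2e+1}(Y).$ It therefore lies in $N^{r-1}V,$ which is contained in $S$ by Theorem~\ref{thm: coniveau}. Hence $AJ'_p(z)=0.$

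\emph{Step 4: conclusion.}
The group $\Griff^r(X)$ is countable, because the Chow varieties of $X$ have countably many components. By Step 3, $\Gamma$ and $\cL$ are countably generated. Write $\cL[1/p]$ as the union of an increasing sequence of finite-dimensional subspaces $W_n,$ and put $\cL_n=\cL\cap W_n.$

The submodule $\cL_n$ spans $W_n,$ so it is open and hence closed. An unbounded closed $\Z_p$-submodule of $W_n$ contains a line, by the compactness of the unit sphere. By Step 2, $\cL_n$ is therefore finitely generated. Each quotient $\cL_{n+1}/\cL_n$ is torsion-free, hence free, so $\cL$ is free. Finally, $T'$ lies in some $\cL_n,$ which is a direct summand of $\cL$ with a free complement. So $\Gamma=\cL/T'$ is the sum of a finitely generated module and a free one.
\end{proof}

\begin{cor}
Let $\rho\leq\aleph_0$ be the dimension of the image of $AJ'_p\otimes\Q_p.$
\begin{enumerate}
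\item The module $\Griff^r(X)\otimes\Z_p$ has a free direct summand of rank $\rho.$ If $\rho$ is infinite, so is $CH^r(X)/p.$
\item An element of $\Griff^r(X)$ that is divisible by all powers of $p$ is killed by $AJ'_p.$
\end{enumerate}
\end{cor}

\begin{proof}
A surjection onto a free module splits. In particular $\dim_{\F_p}CH^r_{hom}(X)/p\geq\rho.$ The kernel of $CH^r_{hom}(X)/p\longrightarrow CH^r(X)/p$ is finite, since $CH^r(X)/CH^r_{hom}(X)$ is finitely generated. This gives (i). For (ii), note that $\bigcap_sp^s\Gamma=0.$
\end{proof}

\section{Torsion in Griffiths intermediate Jacobians}\label{section: Griffiths}

Fix $i$ and $c.$ Let $H=H^i(X,\Q),$ and let $H_{[c]}$ be its largest sub-Hodge structure whose types $(j,i-j)$ all satisfy $c\leq j\leq i-c.$ In this section, $T_p$ is the image of $H^i(X,\Z_p)$ in $V^i.$

Let $R\subset\End(H)$ be the algebra of motivated endomorphisms in the sense of Andr\'e \cite{Andre}. It is a semisimple algebra of Hodge endomorphisms, and it contains those induced by algebraic correspondences. Enlarge $k$ so that all elements of $R$ are defined over $k,$ and so that the algebraic closure $k_0$ of $\Q$ in $k$ splits the center of $R.$ Then $R$ commutes with $G_k$ and acts on the Hodge cohomology of $X_k.$ The isomorphism (\ref{HT}) respects these actions, because it is compatible with algebraic correspondences and hence with the inverses of the hard Lefschetz isomorphisms.

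\begin{defn}\label{defn: T}
We say that $H^i(X)$ satisfies {\bf (T$_p$)} if the image of $\Q_p[G_k]$ in $\End(V^i)$ is the commutant of $R.$ It satisfies {\bf (T)} if it satisfies {\rm (T$_p$)} for all $p$ and, for almost all $p,$ the image of $\Z_p[G_k]$ is the commutant of $R$ in $\End(T_p).$
\end{defn}

By the double commutant theorem, (T$_p$) follows from the Tate conjecture for $X\times X$ together with the semisimplicity of $V^i.$ Condition (T) adds uniformity in $p.$

The center of $R$ is a product of number fields $E,$ and accordingly $H=\bigoplus_EH_E.$ Each $H_E\otimes\Q_p$ decomposes further as $\bigoplus_{\lambda|p}V_\lambda,$ where $\lambda$ runs over the primes of $E$ above $p.$ The algebra generated by $R$ and its commutant is $\prod_E\End_E(H_E).$

\begin{lem}\label{lem: blocks}
Let $\Sigma$ be a set of places such that every embedding $k_0\longrightarrow\bar\Q_p$ is the restriction of a member of $\Sigma.$ Suppose that, for one prime $\lambda$ of $E,$ we have $V_\lambda\subset\Fil^v_{i-c}V^i$ for all $v\in\Sigma.$ Then $H_E\subset H_{[c]}.$
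\end{lem}

\begin{proof}
For $\tau:E\longrightarrow k_0,$ let $h^j(\tau)$ be the dimension of the $\tau$-eigenspace in the $E$-component of $H^{i-j}(X_k,\Omega^j).$ Choose $\sigma:E\longrightarrow\bar\Q_p$ inducing $\lambda.$ Given $\tau,$ there is $v\in\Sigma$ with $v\circ\tau=\sigma.$ By (\ref{HT}), $h^j(\tau)$ is the dimension of the $\sigma$-eigenspace in the weight $j$ part of $V_\lambda\otimes\C_p$ at $v.$ So $h^j(\tau)=0$ for $j>i-c.$ As $\tau$ is arbitrary, $H_E$ has no type $(j,i-j)$ with $j>i-c.$ Hodge symmetry excludes $j<c.$
\end{proof}

\begin{thm}\label{thm: finite}
Consider the image of $N^cH^i(X,\Q/\Z)$ in the cokernel of $H_{[c]}\longrightarrow H^i(X,\Q/\Z).$
\begin{enumerate}
\item If $H^i(X)$ satisfies {\rm (T$_p$)}, the $p$-primary part of this image is finite.
\item If $H^i(X)$ satisfies {\rm (T)}, the whole image is finite.
\end{enumerate}
\end{thm}

\begin{proof}
(i) The subspace $S^cV^i$ is stable under $G_k,$ and under $R$ because $R$ commutes with $G_k.$ By (T$_p$), it is stable under $\prod_E\End_E(H_E)\otimes\Q_p.$ It is therefore a sum of some of the $V_\lambda.$ Lemma~\ref{lem: blocks} gives $S^cV^i\subset H_{[c]}\otimes\Q_p,$ and Theorem~\ref{thm: coniveau} applies.

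(ii) By (i), it suffices to show that the $p$-primary part vanishes for almost all $p.$ Choose a smooth $\cO_{k_0}$-algebra $A\subset k$ with fraction field $k,$ over which $X_k$ has a smooth projective model with free Hodge cohomology. Call a place $v$ \emph{good} if $v(A)\subset\cO.$ Proposition~\ref{prop: good} applies at good places, and $G_k$ permutes them.

For almost all $p,$ every embedding $k_0\longrightarrow\bar\Q_p$ extends to a good place. Indeed, the corresponding special fiber of $\mathrm{Spec}\,A$ is then non-empty. Take a closed point of it and \'etale coordinates near that point. By Hensel's lemma, the point lifts to an integral $\bar\Q_p$-point whose coordinates are algebraically independent over $\Q.$ Such a point is an embedding of $A.$

Put $b=2d-i$ and $a=d-i+c-1.$ After discarding finitely many further primes, we may assume the following.
\begin{itemize}
\item We have $p>b+1,$ and $H^*(X,\Z_p)$ is torsion-free.
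\item The prime $p$ is unramified in each $E,$ and $T_p=\bigoplus_{E,\lambda} T_\lambda$ for $\cO_{E_\lambda}$-lattices $T_\lambda\subset V_\lambda.$
\item The ring $R_p=(R\otimes\Q_p)\cap\End(T_p)$ and the image of $\Z_p[G_k]$ together generate $\prod_{E,\lambda}\End_{\cO_{E_\lambda}}(T_\lambda).$
\end{itemize}
The last item uses (T) and the fact that two orders in a $\Q$-algebra agree at almost all primes.

Let $F_v=\Fil^v_aV^b\cap(H^b(X,\Z_p)\otimes\cO),$ and define
$$T^\flat=\{x\in V^i\mid\varpi^b\langle x,F_v\rangle\subset\cO\text{ for all good }v\}.$$
By Lemma~\ref{lem: pairing} and Proposition~\ref{prop: good}, $T^\flat$ contains every $x$ whose image in $H^i(X,\Q_p/\Z_p)=V^i/T_p$ lies in $N^c.$ It contains $T_p$ and is stable under $G_k.$ It is also stable under $R_p,$ since the transpose of an element of $R_p$ commutes with $G_k$ and so preserves each $F_v.$ Hence $T^\flat=\bigoplus(T^\flat\cap V_\lambda),$ and each summand either equals $T_\lambda$ or contains $p^{-1}T_\lambda.$

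Suppose that the second case occurs for a prime $\lambda$ of $E.$ As $b<p-1,$ we get
$$\langle T_\lambda,F_v\rangle\subset p\varpi^{-b}\cO\subset\m\qquad\text{for all good }v.$$
The module $F_v$ is saturated and stable under the transpose of the projector onto $T_\lambda.$ Its component in $T_\lambda^\vee\otimes\cO$ is thus a saturated submodule contained in $T_\lambda^\vee\otimes\m.$ This component is zero, since a nonzero vector could be divided by a coordinate of largest absolute value. By (\ref{orthogonal}), $V_\lambda\subset\Fil^v_{i-c}V^i$ for all good $v,$ and so $H_E\subset H_{[c]}$ by Lemma~\ref{lem: blocks}.

We conclude that $T^\flat\subset T_p+H_{[c]}\otimes\Q_p,$ as required.
\end{proof}

\begin{cor}\label{cor: finite}
If $H^{2r-1}(X)$ satisfies {\rm (T)}, then $\Griff^r(X)_{tor}$ has finite image in $J^r(X)/J^r_h(X).$ If $H^3(X)$ satisfies {\rm (T)} and $J^2_{alg}(X)=J^2_h(X),$ then $\Griff^2(X)_{tor}$ is finite. With {\rm (T$_p$)} in place of {\rm (T)}, the same statements hold for $p$-primary torsion.
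\end{cor}

\begin{proof}
Apply Theorem~\ref{thm: finite} with $i=2r-1$ and $c=r-1,$ and use (\ref{torsion sequence}) and (\ref{injection}).
\end{proof}

We end by checking (T) in the case announced in the introduction.

\begin{prop}\label{prop: abelian}
If $X$ is an abelian variety satisfying the Mumford-Tate conjecture, then every $H^i(X)$ satisfies {\rm (T)} for $k$ sufficiently large.
\end{prop}

\begin{proof}
Let $G$ be the Mumford-Tate group, with the integral model given by its closure in $GL(H^1(X,\Z)).$ Hodge classes on abelian varieties are motivated (\cite{Andre}), so the commutant $R'$ of $R$ is the linear span of the image of $G$ in $\End(H).$ Put $R'_\Z=R'\cap\End(H^i(X,\Z)).$

For large $k,$ the group $G_k$ acts through an open subgroup $\Gamma_p\subset G(\Z_p),$ and the indices $[G(\Z_p):\Gamma_p]$ are bounded independently of $p$ (\cite[Theorem A]{Cadoret-Moonen}). Since $G$ is connected, $\Gamma_p$ is Zariski dense in it. This gives (T$_p$).

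Let $n=\dim G_\Q.$ For almost all $p,$ the group $G_{\Z_p}$ is smooth with connected special fiber, and the image of $G_{\F_p}$ lies in no linear hyperplane of $R'_\Z\otimes\F_p.$ The preimage of a hyperplane is then a hypersurface of bounded degree in $G_{\F_p}.$ It has $O(p^{n-1})$ rational points, uniformly in $p$ and in the hyperplane. The image of $\Gamma_p$ has bounded index in $G(\F_p),$ and $G(\F_p)$ has at least $(p-1)^n$ elements. So for large $p,$ the image of $\Gamma_p$ spans $R'_\Z\otimes\F_p.$ By Nakayama's lemma, it spans $R'_\Z\otimes\Z_p.$
\end{proof}

\end{document}
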